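\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[A polynomial Szemer\'edi theorem with an explicit gap]{A polynomial Szemer\'edi theorem in $\mathbb{R}$\\ with an explicit gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\ldots,P_k$ be arbitrary real polynomials of degree at most $d$ vanishing at the origin. We show that a set of density $\varepsilon$ in $[0,N]$ contains a progression $x,x+P_1(t),\ldots,x+P_k(t)$ with $t>\delta N^{1/d}$, where $1/\delta$ is bounded by $4d+1$ exponentials in a power of $1/\varepsilon$. We also count the progressions with the same constant, both in $\R$ and in $\Z$.
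\end{abstract}

\maketitle

\section{Introduction}

Bergelson and Leibman \cite{BL96} proved that a set of integers of positive density contains a progression
\begin{equation}\label{prog}
x,\ x+P_1(t),\ \ldots,\ x+P_k(t)
\end{equation}
with $t\neq0$, whenever $P_1,\ldots,P_k\in\Z[t]$ vanish at the origin. The frequency of such progressions has a lower bound depending only on the polynomials and the density \cite{BHMP}. The proofs are ergodic and give no value for it. Following a question of Gowers \cite{Gow01}, density bounds have been found for several classes of families: homogeneous polynomials of one degree \cite{Pre}, distinct degrees \cite{PP,Pel,SW}, arithmetic progressions with polynomial difference \cite{AS}, and recently $t,2t,t^3$ \cite{BGS}.

On the real line, progressions with tiny $t$ exist by Lebesgue's density theorem, and the problem is to make $t$ large. Bourgain \cite{Bou} found $x,x+t,x+t^d$ with $t>\delta N^{1/d}$ in every set of density $\varepsilon$ in $[0,N]$. Durcik, Guo and Roos \cite{DGR} replaced $t^d$ by a polynomial. Chen, Guo and Li \cite{CGL} treated two polynomials of different degrees, with $\delta\geq\exp(-\exp(c\varepsilon^{-6}))$. Krause, Mirek, Peluse and Wright \cite{KMPW} allowed any number of polynomials of distinct degrees, for $N$ large in terms of $\varepsilon$. These results rest on smoothing inequalities, which fail as soon as the polynomials satisfy a linear relation. They do not apply, for instance, to $x,x+t,x+2t,x+t^2$.

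Our first result removes all conditions on the polynomials. We write $\exp^{(m)}$ for the $m$-fold iterate of $\exp$.

\begin{theorem}\label{thm1}
Let $P_1,\ldots,P_k\in\R[t]$ have degree at most $d\geq1$ and vanish at $0$. There is a constant $C=C(P_1,\ldots,P_k,d)$ with the following property. Let $0<\varepsilon\leq1/2$ and
\begin{equation}\label{delta}
\delta=1/\exp^{(4d+1)}\bigl(\varepsilon^{-C}\bigr).
\end{equation}
If $N\geq1$ and $S\subset[0,N]$ is measurable with $|S|\geq\varepsilon N$, then
\[
\int_0^N\!\!\int_0^{N^{1/d}}\one_S(x)\prod_{i=1}^k\one_S(x+P_i(t))\,\mathrm{d}t\,\mathrm{d}x>\delta N^{1+1/d}.
\]
In particular $S$ contains a progression \eqref{prog} with $t>\delta N^{1/d}$.
\end{theorem}

The power $N^{1/d}$ is optimal when some $P_i$ has degree $d$. The height of the tower depends only on $d$. For the families covered by \cite{CGL,KMPW}, the constants obtained there are much better than \eqref{delta}.

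Our second result is the corresponding count in the integers.

\begin{theorem}\label{thm2}
Let $P_1,\ldots,P_k\in\Z[t]$ have degree at most $d\geq1$ and vanish at $0$. There is a constant $C$ such that the following holds for $0<\varepsilon\leq1/2$, with $\delta$ as in \eqref{delta}. If $N\geq1/\delta$ and $S\subset[N]$ has at least $\varepsilon N$ elements, then \eqref{prog} lies in $S$ for at least $\delta N^{1+1/d}$ pairs $(x,t)\in[N]\times[N^{1/d}]$.
\end{theorem}

This implies an iterated logarithmic bound for sets without progressions, but the point of the theorem is the count. A polynomial pattern is in general not invariant under dilations, so the averaging argument of Varnavides \cite{Var} does not turn a density bound into a count.

We now describe the proof. The main difficulty is that, for $t\approx N^{1/d}$, the pattern lives on several scales. The six points
\[
x,\ x+t,\ x+2t,\qquad x+t^2,\ x+t^2+t,\ x+t^2+2t
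\]
form two clusters of diameter about $N^{1/2}$. The set $S$ may have a different structure on each interval of that length, and Gowers norms control the count only on such intervals (see the examples in \cite{KKL}). We cannot pass to one of the intervals, since this would make $t$ small. Instead we group the points according to the coefficient of $t^d$ and prove that, after a suitable localization, the clusters are almost independent. Each cluster is a pattern of degree $d-1$, so the count follows by induction on $d$.

To keep the scales apart we replace the large parameter by an indeterminate $\tau$, and look for the pattern among polynomials in $\tau$ (Section \ref{sec2}). The coefficients of these polynomials range over boxes spanned by many powers of a number $q$. Such a box contains smaller boxes of the same kind together with all polynomial expressions in their elements. This lets us localize many times without changing the pattern (Section \ref{sec3}).

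Working upwards through the degrees, we replace each cluster by a structured function, in a way that stays valid over many further localizations. For this we need an estimate by Gowers norms for counts with weights (Section \ref{sec4}) and an energy argument (Section \ref{sec5}). At the top degree, any remaining structure would be visible on some smaller box. This contradicts the stability already achieved, so the top clusters can be replaced by constants (Section \ref{sec6}).

Several ingredients are adapted from earlier work. Section \ref{sec4} uses Bergelson's PET induction \cite{Ber} and concatenation, which is due to Tao and Ziegler \cite{TZ}. Lemma \ref{concat} follows the quantitative arguments of Kuca \cite{Kuc} and Kravitz, Kuca and Leng \cite{KKL}. Section \ref{sec5} is modelled on Walsh's proof of norm convergence \cite{Wal} (see also \cite{ZK}), and our uses of duality are in the spirit of \cite{Gow10}. Boxes spanned by monomials go back to the polynomial Hales--Jewett theorem \cite{BL99}, and selecting a stable scale goes back to Bourgain \cite{Bou}. Appendix \ref{appA} adapts the treatment of nilsequences by Leng, Sah and Sawhney \cite{LSS2}. Their inverse theorem \cite{LSS1} is the only deep result that we quote.

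\medskip

\emph{Notations.} We put $[N]=\Z\cap[1,N]$ and $e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\Z$. From Section \ref{sec3} on, all measures are finitely supported probability measures and, outside the appendices, all functions are real. A measure is \emph{$\zeta$-invariant} under a set if translation by any element of the set changes it by at most $\zeta$ in total variation. A quantity is \emph{bounded} if it is at most a constant depending only on $d$ and on the set $F$ fixed below. The letter $C$ and implied constants are bounded and may change from line to line.

\section{Reduction of Theorems \ref{thm1} and \ref{thm2}}\label{sec2}

Let $F$ consist of $0$, $1$ and the coefficients of the $P_i$. We shall find the larger pattern
\[
\cG_d=\{c_1y+\cdots+c_dy^d: c_1,\ldots,c_d\in F\},\qquad \cG_0=\{0\}.
\]
Let $a_1,\ldots,a_{\mathfrak e}$ be the absolute values of the nonzero elements of $F$, and let $\cO=\Z[a_1,\ldots,a_{\mathfrak e}]\subset\R$. Let $V_j$ be the space of real polynomials of degree at most $j$ in an indeterminate $\tau$. For $q>0$ and $n\geq1$ consider the \emph{generators}
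\begin{equation}\label{gens}
a^\beta q^l\tau^i\in V_j,\qquad \beta\in\Z_{\geq0}^{\mathfrak e},\quad l\geq1,\quad |\beta|+l\leq n,\quad 0\leq i\leq j.
\end{equation}
They form an indexed family of size at most $(j+1)n^{\mathfrak e+1}$, and need not be linearly independent. Let $B_j(q,n,L)$ be the set of their integer combinations in which the absolute values of the coefficients sum to at most $L$. Let $\lambda_j(q,n,L)$ be the law of a combination whose coefficients are independent and uniform in $[L]$. Then
\[
B_j(q,n,L)\,B_{j'}(q,n',L')\subset B_{j+j'}(q,n+n',LL'),
\]
and $\lambda_j(q,n,L)$ is $(L'/L)$-invariant under $B_j(q,n,L')$.

\begin{proposition}\label{main}
Let $d\geq0$ and $0<\alpha\leq1/2$. There are integers $n,L,K\leq\exp^{(4d)}(\alpha^{-C})$ such that the following holds for every $q>0$. The measure $\lambda=\lambda_d(q,n,L)$ is supported in $B_d(q,K,K)$. There is a list of at most $K$ pairs $(x,y)\in B_d(q,K,K)\times B_1(q,K,K)$, each satisfying
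\[
y=u_0+u_1\tau,\qquad u_0\geq0,\qquad u_1\geq\min(q,1/2)^K,
\]
such that every $A\subset V_d$ with $\lambda(A)\geq\alpha$ contains $\{x+Q(y):Q\in\cG_d\}$ for some pair in the list.
\end{proposition}

The proposition is proved in Sections \ref{sec3}--\ref{sec6}. We first deduce the theorems from it. Take $\alpha=\varepsilon/4$ and put $K'=K(\max_i a_i)^K$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $q=1/K'$. For $0\leq t\leq N^{1/d}$ we have $0\leq\varphi(t)\leq N$ for all $\varphi\in\supp\lambda$, and $0\leq y(t)\leq N^{1/d}$ for all $y$ in the list. Choose $(x_0,t)$ uniformly in $[-N,N]\times[0,N^{1/d}]$ and let
\[
A=\{\varphi\in V_d:x_0+\varphi(t)\in S\}.
\]
Then $\E\lambda(A)\geq\varepsilon/2$, so $\lambda(A)\geq\varepsilon/4$ with probability at least $\varepsilon/4$. Hence there is one pair $(x,y)$ such that, with probability at least $\varepsilon/4K$,
\[
x_0+x(t)+Q(y(t))\in S\quad\text{for all }Q\in\cG_d.
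\]
The map $(x_0,t)\mapsto(x_0+x(t),y(t))$ is injective and has Jacobian $u_1\geq\exp(-CK^2)$. The integral in the theorem is therefore at least $u_1\varepsilon N^{1+1/d}/2K$. This exceeds $\delta N^{1+1/d}$ if the constant in \eqref{delta} is large enough. The region $t\leq\delta N^{1/d}$ contributes at most $\delta N^{1+1/d}$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $q=1$, so that all generators have integer coefficients and $u_1\geq1$. Repeat the argument with $x_0$ uniform in $\Z\cap(-N,N]$ and $t$ uniform in $[N^{1/d}/K']$. For $N\geq (K')^d$ it produces at least $\varepsilon N\lfloor N^{1/d}/K'\rfloor/2K$ pairs.
\end{proof}

\begin{remark}
The same proof applies with an orbit in place of $[N]$. If $U$ is an invertible transformation preserving a probability measure $m$, and $m(S)\geq\varepsilon$, then for all $M\geq1/\delta$
\[
\E_{t\in[M]}\,m\bigl(S\cap U^{-P_1(t)}S\cap\cdots\cap U^{-P_k(t)}S\bigr)\geq\delta.
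\]
\end{remark}

\section{Reduction of Proposition \ref{main}}\label{sec3}

We use induction on $d$. For $d=0$ take $n=L=K=1$ and the single pair $(q,q\tau)$. From now on $d\geq1$, and $K$ denotes the number given by the proposition for $d-1$ and $\alpha/8$. Enlarging it, we may assume that $K\geq C/\alpha$.

\subsection{Scales}
Put
\[
T=K^{C_1},\quad \zeta=K^{-C_2},\quad n_t=K^{3(T+1-t)},\quad E_0=\lceil\exp\exp(n_0^{C_3})\rceil,\quad L_t=E_0^{E_0^{2(T-t)}}
\]
for $0\leq t\leq T$. The integers $C_1,C_2,C_3$ are chosen after all other bounded constants, in this order. The index $t$ is called the \emph{depth}. Write
\[
\lambda_j^t(q)=\lambda_j(q,n_t,L_t),\qquad \cB_j^t(q)=B_j(q,n_t,L_t^2)\supset\supp\lambda_j^t(q).
\]
A \emph{successor} of $q$ at depth $t$ is a number $q^+=mg$, where $m$ is an integer and
\[
1\leq m\leq L_{t+1}^{E_0},\qquad g\in B_0(q,2K,2K),\qquad g\geq\min(q,1/2)^{2K}.
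\]
In particular $q$ is a successor of itself. Since $n_t=K^3n_{t+1}$ and $L_t=L_{t+1}^{E_0^2}$, multiplying out gives two facts.

\begin{enumerate}
\item[(S1)] Consider an integer polynomial in the $a_i$ and in elements of $\cB^{t+1}_d(q^+)$, every monomial of which contains one of the latter. Suppose that its degree and the sum of the absolute values of its coefficients are at most $2K$. If its value is in $V_j$, then it is in $B_j(q,n_t,L_t^{1/2})$. In particular the value lies in $\cB_j^t(q)$, and $\lambda_j^t(q)$ is $\zeta$-invariant under it.
\item[(S2)] If $m_1\mid m$ and $g=g_1g_2$ with $g_2\in B_0(q,2K,2K)$, then
$\cB_j^{t+1}(q^+)\subset m_1g_1B_j(q,n_t,L_t^{1/2})$.
\end{enumerate}

A \emph{node} $\omega$ of depth $t$ is a pair $(x_\omega,q_\omega)\in V_d\times(0,\infty)$, recorded together with its ancestors. We write $\lambda_\omega$ for the translate of $\lambda_d^t(q_\omega)$ by $x_\omega$, and $\cB_j(\omega)=\cB_j^t(q_\omega)$. The root is $(0,q)$. In one \emph{step} we first choose a successor $q^+$ of $q_\omega$, then sample $x^+$ from $\lambda_\omega$, and move to the child $(x^+,q^+)$. The choice of $q^+$ may depend on $\omega$.

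A \emph{state} is the random node reached from the root after a given number of steps, under some rule for the choices. A \emph{refinement} of a state is obtained by making further steps. By (S1), the average of $\lambda_{\omega'}$ over the children $\omega'$ of $\omega$ is within $\zeta$ of $\lambda_\omega$. So for every refinement and every $f$ with $|f|\leq1$,
\begin{equation}\label{mart}
\E\bigl[\E_{\lambda_{\omega'}}f\,\big|\,\omega\bigr]=\E_{\lambda_\omega}f+O(T\zeta).
\end{equation}
Objects attached to a node are inherited by its descendants. All statements below tacitly assume that the depths involved are at most $T$.

\subsection{Weights and tests}
Let $M$ be a real vector space and $\cB\subset M$. A \emph{$p$-correlation on $\cB$} is a function that agrees on $\cB$ with a finite convex combination of functions
\begin{equation}\label{corr}
y\mapsto\E_{\vartheta\sim\rho}\prod_{R\in\mathcal S}G_R(\vartheta+R(y)).
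\end{equation}
Here $\mathcal S$ is a list of at most $p$ polynomial maps of degree at most $p$ from $M$ to another vector space, $|G_R|\leq1$, and $\rho$ is $p\zeta$-invariant under $R(\cB)$ for each $R$. A product of a $p$-correlation and a $p'$-correlation is a $(p+p')$-correlation, as one sees by taking the two variables $\vartheta$ independent. Composing with a polynomial map of bounded degree into $\cB$ again gives a correlation, with a larger bounded parameter.

Let $M$ be a product of boundedly many spaces $V_j$. Unless we say otherwise, $M=V_1$. We write $\cB^t(q)$ and $\cB(\omega)$ for the corresponding products of boxes. Let $\omega$ have depth $t$.

\begin{itemize}
\item A \emph{$p$-weight} at $\omega$ is a function $W:V_d\times M\to[-1,1]$ such that $W(x,\cdot)$ is a $p$-correlation on $\cB(\omega)$ for every $x$. No relation between different $x$ is required.
\item $\Sigma_j^p(\omega)$ is the set of $\Phi:V_d\times V_1\to[-1,1]$ such that $u\mapsto\Phi(z+u)$ is a $p$-correlation on $\cB_j(\omega)\times\cB_1(\omega)$ for every $z$. This set is convex and translation invariant, and its elements are $p$-weights.
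\item A measure $\mu$ on $M$ is \emph{$p$-admissible} at $\omega$ if there is a chain of successors $q_\omega=q_0,q_1,\ldots,q_p$ such that $\mu$ is supported in $\cB^{t+1}(q_1)$ and is $p\zeta$-invariant under $\cB^{t+p}(q_p)$.
\end{itemize}
All three classes grow with $p$, and the first two also grow when we pass to a descendant. We write
\[
\langle W,\Theta\rangle_{\omega,\mu}=\E_{x\sim\lambda_\omega}\E_{y\sim\mu}W(x,y)\Theta(x,y).
\]

Fix $1\leq j\leq d$ and a finite nonempty set $\cQ$ of nonzero polynomials in $\cO[y]$, all of whose monomials have degree between $j$ and $d$. A \emph{test of level $j$} at $\omega$ is a pair $(\mu,\Theta)$, where $\mu$ is $p$-admissible and
\[
\Theta(x,y)=\prod_{Q\in\cQ}W_Q(x+Q(y),y)
\]
with $p$-weights $W_Q$ at $\omega$. Let functions $W,W'$ be attached to the nodes of a state. We say that \emph{$W'$ replaces $W$ with error $\eta$ for $J$ steps} if
\begin{equation}\label{replace}
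\E_\omega\sup_{(\mu,\Theta)}\bigl|\langle W-W',\Theta\rangle_{\omega,\mu}\bigr|\leq\eta
\end{equation}
on every refinement by at most $J$ steps. The supremum is over all tests at $\omega$.

\begin{proposition}\label{key}
Given $j$, $\cQ$ and $p$, there are $p'$ and $C$ with the following property. Let $0<\eta\leq1/2$, $J\geq1$ and $T\zeta\leq\eta^C$. Let a $p$-weight $W$ be attached to each node of a state, and suppose that it is independent of $y$ if $j=1$. Then there are a refinement by at most $J\eta^{-C}$ steps, and functions $\Phi\in\Sigma_j^{p'}(\omega)$ attached to its nodes, such that $\eta^{-C}\Phi$ replaces $W$ with error $\eta$ for $J$ steps. If $j=d$, each $\Phi$ can be taken to be constant.
\end{proposition}

In the rest of this section we show that Proposition \ref{key} implies Proposition \ref{main}.

\subsection{Counting the pattern}
Let $\lambda_d^0(q)(A)\geq\alpha$, and put
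\[
N_i(\omega,\mu)=\E_{x\sim\lambda_\omega}\E_{y\sim\mu}\prod_{Q\in\cG_i}\one_A(x+Q(y)),\qquad \kappa=\frac{\alpha}{8K}.
\]

\begin{lemma}\label{pos}
If $\lambda_\omega(A)\geq\alpha/2$, there is a $3$-admissible measure $\mu$ with $N_{d-1}(\omega,\mu)\geq\kappa$. Every $y\in\supp\mu$ has nonnegative constant term, and its coefficient of $\tau$ is at least $\min(q_\omega,1/2)^{K+1}$.
\end{lemma}

\begin{proof}
Let $t$ be the depth of $\omega$. Let $\lambda'$ be the measure on $V_{d-1}$ given by the induction hypothesis for $q_\omega$. Choose $x\sim\lambda_\omega$ and $y'\sim\lambda_1^{t+2}(q_\omega)$. Substituting $y'$ for $\tau$, put
\[
A'=\{\varphi\in V_{d-1}:x+\varphi(y')\in A\}.
\]
By (S1) we have $\E\lambda'(A')\geq\alpha/2-\zeta$, so $\lambda'(A')\geq\alpha/8$ with probability at least $\alpha/4$. Hence one pair $(\varphi,u_0+u_1\tau)$ of the list works with probability at least $\alpha/4K$. Let $\mu$ be the law of $u_0+u_1y'$. Shifting $x$ by $\varphi(y')$ gives $N_{d-1}\geq\alpha/4K-\zeta\geq\kappa$. By (S1) and (S2), $\mu$ is admissible with the chain $q_\omega,q_\omega,q_\omega,u_1q_\omega$. The last claim holds because both coefficients of $y'$ are at least $q_\omega$.
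\end{proof}

Let $\mathcal P_j$ be the set of polynomials $c_jy^j+\cdots+c_dy^d$ with coefficients in $F$. Given functions $W_Q$ for $Q\in\mathcal P_j$, consider the averages
\begin{equation}\label{aver}
\E_{x\sim\lambda_\omega}\E_{y\sim\mu}\prod_{Q\in\mathcal E}W_Q(x+Q(y),y),
\end{equation}
where $\mathcal E$ is either all of $\mathcal P_j$ or the set of its elements with a given value of $c_d$. We start at the root with $j=1$ and $W_Q(x,y)=\one_A(x)$. The averages are then $N_d$ and $|F|$ copies of $N_{d-1}+O(\zeta)$.

At level $j$ we apply Proposition \ref{key} to the functions $W_Q$ one after another, with $\cQ=\{Q'-Q:Q'\in\mathcal P_j,\ Q'\neq Q\}$. After shifting $x$ by $Q(y)$, the change that this causes in \eqref{aver} is a multiple of the pairing in \eqref{replace}; absent factors are taken to be $1$. The multiple is at most the product of the factors $\eta^{-C}$ that arose in earlier applications.

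When level $j<d$ is finished, every $W_Q$ is a multiple of an element of $\Sigma_j^{p'}$. We make one more step, and for $Q\in\mathcal P_{j+1}$ we define a new function
\[
W_Q(x,y)=\prod_{c\in F}W_{Q+cy^j}(x+cy^j,y),
\]
where the functions on the right are those of level $j$. This regrouping does not change the averages. By (S1), the new $W_Q$ is a multiple of a weight with bounded parameter, so we can go on to level $j+1$. After level $d$ the functions $W_{cy^d}$ are constants $b_c$, depending on the node.

There are boundedly many applications in all. Put $\eta_0=\alpha(\kappa/2)^{|F|}/8$. We choose the errors in forward order, each so small that its effect on \eqref{aver} is at most $\eta_0/C$. They are all at least $\eta_0^{O(1)}$. We then choose the numbers $J$ in backward order, each large enough to cover all later steps. The total number of steps is $\eta_0^{-O(1)}$, which is less than $T/2$ if $C_1$ is large. The conditions $T\zeta\leq\eta^C$ hold if $C_2$ is large. On the final state we obtain
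\[
\E_\omega\sup_\mu\Bigl(\Bigl|N_d(\omega,\mu)-\prod_{c\in F}b_c\Bigr|+\sum_{c\in F}|N_{d-1}(\omega,\mu)-b_c|\Bigr)\leq\eta_0,
\]
where $\mu$ runs over the $3$-admissible measures.

By \eqref{mart}, $\lambda_\omega(A)\geq\alpha/2$ with probability at least $\alpha/4$. At some such node the supremum is at most $\frac12(\kappa/2)^{|F|}$. Take $\mu$ from Lemma \ref{pos}. Then $b_c\geq\kappa/2$ for all $c$, and so $N_d(\omega,\mu)>0$.

Thus $A$ contains the pattern for some $x\in\supp\lambda_\omega\subset\cB_d^0(q)$ and $y\in\supp\mu\subset\cB_1^0(q)$. The constant term of $y$ is nonnegative, and its coefficient of $\tau$ is at least $\min(q,1/2)^{(2K)^{T+1}}$. We put all such pairs in the list. Its length is at most
\[
(3L_0^2)^{(d+3)n_0^{\mathfrak e+1}}\leq\exp^{(3)}(n_0^{O(1)})\leq\exp^{(4)}(K^{O(1)})\leq\exp^{(4d)}(\alpha^{-O(1)}).
\]
This proves Proposition \ref{main}, with $n=n_0$ and $L=L_0$.

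\section{Control by a Gowers norm}\label{sec4}

For $|X|\leq1$ and $0\leq Y\leq1$ we write $X\preceq Y$ if $|X|^C\leq C(Y+\zeta)$. This relation is transitive, and by Jensen's inequality it can be averaged.

\subsection{Box norms}
Fix a base measure for a variable $z$, and let $|f|\leq1$. For $u=(u_l^0,u_l^1)_{l\leq s}$ put
\[
\Delta_uf(z)=\prod_{\chi\in\{0,1\}^s}f(z+u_1^{\chi_1}+\cdots+u_s^{\chi_s}),\qquad [f]_{\mu_1,\ldots,\mu_s}=\E_z\E_u\Delta_uf(z),
\]
where $u_l^0,u_l^1\sim\mu_l$ are independent. This quantity is nonnegative for $s\geq1$ and symmetric in the measures. We write $\nu^{(s)}$ for a list of $s$ copies of $\nu$. Any sublist $\boldsymbol\kappa$ can be \emph{frozen} by means of the identity $[f]_{\boldsymbol\mu,\boldsymbol\kappa}=\E_v[\Delta_vf]_{\boldsymbol\mu}$, where $v$ is the variable belonging to $\boldsymbol\kappa$.

The base measure will always be $O(\zeta)$-invariant under the supports of the measures involved. Therefore
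\begin{equation}\label{dual}
[f]_{\mu_1,\ldots,\mu_s}=\E_zf(z)\cD f(z)+O(\zeta),\qquad \cD f(z)=\E_u\prod_{\chi\neq0}f\Bigl(z+\sum_l\chi_l(u_l^1-u_l^0)\Bigr).
\end{equation}
If $\mu$ is $O(\zeta)$-invariant under $\supp\nu$, then
\begin{equation}\label{mono}
[f]_{\mu,\boldsymbol\kappa}\leq[f]_{\nu,\boldsymbol\kappa}+O(\zeta).
\end{equation}
To see this, freeze $\boldsymbol\kappa$, replace $\mu$ by $\mu*\nu$ in $\E_z(\E_{u\sim\mu}f(z+u))^2$, and move the average over $\mu$ outside the square.

\begin{lemma}\label{concat}
Let $\mu_{1,h},\ldots,\mu_{s,h}$ be measures depending on a random parameter $h$, and let $h_1,\ldots,h_b$ be independent copies of $h$, with $s$ and $b$ bounded. Suppose that for each $i$, with probability $1-O(\zeta)$, the measure $\mu_{i,h_1}*\cdots*\mu_{i,h_b}$ is $O(\zeta)$-invariant under $\supp\nu$. Then, for a bounded $s'$ depending only on $s$ and $b$,
\[
\E_h[f]_{\mu_{1,h},\ldots,\mu_{s,h}}\preceq[f]_{\nu^{(s')}}.
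\]
\end{lemma}

\begin{proof}
We first show that, for any measures $\mu_h$ and any lists $\boldsymbol\kappa_h$ of bounded length,
\begin{equation}\label{double}
\E_h[f]_{\mu_h,\boldsymbol\kappa_h}\preceq\E_{h,h'}[f]_{\mu_h*\mu_{h'},\boldsymbol\kappa_h,\boldsymbol\kappa_{h'}}.
\end{equation}
By \eqref{dual} and the Cauchy--Schwarz inequality, the left side is $\preceq\E_{h,h'}\E_z\cD_hf\,\cD_{h'}f$. Let $u,v$ be the variables of $\mu_h,\boldsymbol\kappa_h$, and let $\tilde u,\tilde v$ be those of $\mu_{h'},\boldsymbol\kappa_{h'}$. Shift $z$ by $\sum_lv_l^0+\sum_l\tilde v_l^0$. Every factor is now independent of one of the variables $v_l^0,\tilde v_l^0$, except for two. The product of these two is $f^*(z+\sum v_l^0+\sum\tilde v_l^0)$, where
\[
f^*(z)=f(z+u^1-u^0)f(z+\tilde u^1-\tilde u^0).
\]
Applying the Cauchy--Schwarz inequality once for each $v_l^0$ and $\tilde v_l^0$ removes the other factors and leaves $\E_{u,\tilde u}[f^*]_{\boldsymbol\kappa_h,\boldsymbol\kappa_{h'}}$. Now shift $z$ by $u^0+\tilde u^0$. Since $u^1+\tilde u^0$ and $u^0+\tilde u^1$ are independent with law $\mu_h*\mu_{h'}$, we get \eqref{double}.

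We prove the lemma by induction on $s$. Write $\boldsymbol\kappa_h=(\mu_{2,h},\ldots,\mu_{s,h})$. Apply \eqref{double} $b-1$ times, each time to the newest copy of $h$, with the older copies fixed and their lists $\boldsymbol\kappa$ frozen. This leads to
\[
\E_{h_1,\ldots,h_b}[f]_{\theta,\boldsymbol\kappa_{h_1},\ldots,\boldsymbol\kappa_{h_b}},
\]
where $\theta$ has $\mu_{1,h_1}*\cdots*\mu_{1,h_b}$ as a convolution factor. By \eqref{mono} we may replace $\theta$ by $\nu$. If $s>1$, apply the induction hypothesis to $h_1,\ldots,h_b$ in turn, freezing all other measures.
\end{proof}

\subsection{Removing a correlation}
In \eqref{corr}, factors whose maps differ by a constant can be multiplied into one. So we regard $\mathcal S$ as a set of maps modulo constants, and call it a \emph{system}. The \emph{reductions} of $\mathcal S$ at $R_*\in\mathcal S$ are the systems
\[
\{(R-R_*)(\cdot+m),\ (R-R_*)(\cdot+m'):R\in\mathcal S,\ R\neq R_*\},\qquad m,m'\in M.
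\]
The empty system has complexity $0$. A nonempty system has complexity at most $c$ if, for some $R_*$, all its reductions at $R_*$ have complexity at most $c-1$. When convenient we replace the empty system by $\{0\}$, with $G_0=1$.

The complexity is bounded in terms of $p$ alone, by the usual PET argument. Define the \emph{type} of a family of nonconstant polynomial maps by counting its distinct leading forms in each degree. Order types lexicographically, starting from the top degree. Translation does not change a leading form. So if we subtract a member of least degree from all members and discard constants, the type decreases, even if translates of the members have been added first. Apply this to $\{R-R_*:R\neq R_*\}$, and take a member of least degree as the next $R_*$. The type decreases at each reduction and the size at most doubles, so the process stops after boundedly many reductions.

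\begin{lemma}\label{anti}
Let $c\geq1$, and let $\mu$ be $O(\zeta)$-invariant under $\supp\nu$. Let $w$ be a $p$-correlation, with systems of complexity at most $c$, on a set containing all sums of an element of $\supp\mu$ and at most $c$ elements of $\supp\nu$. If $|f|\leq1$, then, with base measure $\mu$,
\[
\E_\mu wf\preceq[f]_{\nu^{(c)}}.
\]
\end{lemma}

\begin{proof}
We may assume that $w$ has the form \eqref{corr}. Replace $y$ by $y+h$ with $h\sim\nu$, and shift $\vartheta$ by $-R_*(y+h)$. The factor $G_{R_*}$ is now independent of $h$. The Cauchy--Schwarz inequality in $(y,\vartheta)$ gives
\[
|\E_\mu wf|^2\leq\E_{h,h'}\E_y\,w_{h,h'}(y)f(y+h)f(y+h')+O(\zeta),
\]
where $w_{h,h'}$ is a correlation whose system is a reduction of $\mathcal S$. If $c=1$ then $w_{h,h'}=1$ and we are done. Otherwise use induction on $c$.
\end{proof}

\subsection{Tests}
The next lemma shows that a test of level $j$ sees only structure that a weight has jointly along $V_j\times V_1$.

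\begin{lemma}\label{control}
Given $j$, $\cQ$ and $p$, there is a bounded $s$ with the following property. Let $\omega$ have depth $t$, and let $\mu$ be $p$-admissible at $\omega$ with chain $q_0,\ldots,q_p$. Then $q_p$ has a successor $q'$ such that, with base measure $\lambda_\omega\times\mu$,
\[
\langle U,\Theta\rangle_{\omega,\mu}\preceq[U]_{\nu^{(s)}}.
\]
This holds for all tests $(\mu,\Theta)$ of level $j$, all $\nu$ supported in $\cB_j^{t+p+1}(q')\times\cB_1^{t+p+1}(q')$, and all $p$-weights $U$, which we assume to be independent of $y$ if $j=1$.
\end{lemma}

\begin{proof}
By (S1), $\lambda_\omega$ is $\zeta$-invariant under all the shifts of $x$ made below, and all weights are evaluated with second argument in $\cB_1(\omega)$. Put $H=1/\zeta$.

\emph{Step 1: reduction to linear polynomials.} We consider expressions
\begin{equation}\label{pet}
\E_h\Bigl|\E_{x,y}W_0^h(x,y)\,U(x+Q_1(y,h),y)\prod_{b\geq2}W_b^h(x+Q_b(y,h),y)\Bigr|.
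\end{equation}
Here $h$ is a tuple of parameters, the $W_b^h$ are weights, and the $Q_b\in\cO[y,h]$ satisfy three conditions:
\begin{itemize}
\item the $Q_b$ and their differences are nonconstant in $y$;
\item $Q_1$ has maximal degree in $y$;
\item every monomial of every $Q_b$ has total degree between $j$ and $d$.
\end{itemize}
Shifting $x$ by an element of $\cQ$ of maximal degree puts $|\langle U,\Theta\rangle|$ in this form, with no parameters.

Suppose that $Q_1$ has degree at least $2$ in $y$. For fixed $x$ and $h$, remove $W_0^h$ by Lemma \ref{anti}, using the uniform measure on $\{q_p(\xi+\xi'\tau):\xi,\xi'\in[H]\}$. After a shift of $y$, the remaining factors are replaced by copies with polynomials $Q_b(y+\chi\cdot h',h)$, $\chi\in\{0,1\}^c$. Each new parameter has the form $q_p(\xi+\xi'\tau)$. The integers $\xi,\xi'$ are independent, lie in $[-H,H]$, and take each value with probability at most $\zeta$.

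Choose $Q_*$ as follows. If some $Q_b$ has smaller degree than $Q_1$, take one of least degree. Otherwise take one whose leading coefficient differs from that of $Q_1$, if there is one, and $Q_*=Q_1$ if there is none. Subtract $Q_*(y+h_1',h)$ from all the polynomials by shifting $x$. Then multiply together the factors whose polynomials differ by a constant in $y$.

The copy of $U$ with $\chi=0$ is not merged with any other factor. Indeed, $Q_1(y,h)-Q_b(y+\chi\cdot h',h)$ is nonconstant in $y$ for $b\neq1$, as we see by setting $h'=0$. It is also nonconstant for $b=1$ and $\chi\neq0$, because $Q_1$ is nonlinear. By the choice of $Q_*$, the polynomial of this copy still has maximal degree. The condition on monomials is preserved. We thus obtain an expression \eqref{pet} of smaller type. After boundedly many repetitions all the $Q_b$ are linear in $y$.

\emph{Step 2: the linear case.} Shift $x$ so that $U$ is evaluated at $(x,y)$. The other factors now have the form $W_b^h(x+\ell_b(h)y,y)$. Each $\ell_b\in\cO[h]$ is nonzero, and its monomials have degree between $j-1$ and $d-1$. Let $\mu_{b,h}$ be the law of $(-\ell_b(h)v,v)$, where $v\sim\lambda_1^{t+p}(q_p)$.

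Use $x+\ell_b(h)y$ and $y$ as variables and apply Lemma \ref{anti}. This removes $W_b^h$, and differences the other factors boundedly many times along $\mu_{b,h}$. The differenced weights keep their form. Doing this for each $b$, we find that \eqref{pet} is $\preceq\E_h[U]_{\boldsymbol\mu_h}$, where $\boldsymbol\mu_h$ is a bounded list of measures $\mu_{b,h}$.

\emph{Step 3: concatenation.} Fix $b$, and let $\boldsymbol\xi$ be the tuple of all the integers $\xi,\xi'$ defining $h$. Expand
\[
(-\ell_b(h),1)=\sum_{|u|\leq d}\mathbf v_u\boldsymbol\xi^u.
\]
Take as many independent copies $\boldsymbol\xi_{(i)}$ as there are exponents $u$. By the Schwartz--Zippel lemma, $\Delta=\det(\boldsymbol\xi_{(i)}^u)$ is nonzero with probability $1-O(\zeta)$, and $|\Delta|\leq H^{O(1)}$. In that case Cramer's rule writes each $\Delta\mathbf v_u$ as a combination of the vectors $(-\ell_b(h_{(i)}),1)$, with integer coefficients of size $H^{O(1)}$. Hence the convolution of the measures $\mu_{b,h_{(i)}}$ is $\zeta$-invariant under
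\begin{equation}\label{dirs}
\Delta\mathbf v_u\cdot B_1\bigl(q_p,n_{t+p},L_{t+p}^{1/2}\bigr)\qquad\text{for every }u.
\end{equation}

Choose a monomial of $\ell_b$, with coefficient $\gamma_b\neq0$ and degree $e_b\in[j-1,d-1]$. Suppose first that $j\geq2$. Then $\mathbf v_0=(0,1)$. Expanding the chosen monomial shows that, for each $0\leq i\leq e_b$, some $\mathbf v_u$ is a bounded nonzero integer multiple of $(\gamma_bq_p^{e_b}\tau^i,0)$. Put
\[
q'=\lceil H^C\rceil!\,\Bigl|\prod_b\gamma_b\Bigr|\,q_p^d.
\]
This is a successor of $q_p$. By (S2) and $j\leq e_b+1$, every element of $\cB_j^{t+p+1}(q')\times\cB_1^{t+p+1}(q')$ is a sum of boundedly many elements of the sets \eqref{dirs}. Lemma \ref{concat} now finishes the proof. If $j=1$, then $U$ is independent of $y$, so we may discard the second coordinate of all the measures and argue in the same way.
\end{proof}

\begin{lemma}\label{hb}
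Given $j$, $\cQ$ and $p$, there are $p'$ and $C$ such that the following holds when $0<\eta\leq1/2$ and $\zeta\leq\eta^C$. Let $(\mu,\Theta)$ be a test of level $j$ at $\omega$. The chain of $\mu$ can be extended by boundedly many successors so that, for each $\Psi\in\Sigma_j^p(\omega)$, there is a function $\Phi$ with
\[
\bigl|\langle W,\Psi\Theta-\eta^{-C}\Phi\rangle_{\omega,\mu}\bigr|\leq\eta\quad\text{for all $p$-weights $W$ at $\omega$}.
\]
This function belongs to $\Sigma_j^{p'}(\omega')$ for the nodes $\omega'$ at the end of the extended chain. If $j=1$, we restrict to $W$ and $\Psi$ independent of $y$, and then $\Phi$ is also independent of $y$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{control}, with $2p$ in place of $p$, to $U=W\Psi$. Take $\nu=\lambda_j^{t'}(q')\times\lambda_1^{t'}(q')$, where $t'$ is the depth belonging to $q'$. By \eqref{dual},
\[
\langle W,\Psi\Theta\rangle\leq\eta/2+\eta^{-C}\langle W,\Psi\,\cD U\rangle.
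\]
The function $\cD U$ belongs to $\Sigma_j^{O(1)}$ one step after $q'$. To see this, take $\vartheta=(u_l^1-u_l^0)_l$. The factor of $\cD U(z+u)$ with index $\chi$ is a function of $\vartheta+R_\chi(u)$, where $R_\chi$ places $u$ in one coordinate $l$ with $\chi_l=1$. The law of $\vartheta$ is invariant as required, by (S1).

Thus for each $W$ there is $\Phi\in\Sigma_j^{p'}$ with $\langle W,\Psi\Theta-\eta^{-C}\Phi\rangle\leq\eta/2$. Both classes are convex and uniformly bounded, and the pairing involves only finitely many points. The minimax theorem gives a single $\Phi$ for which the pairing is at most $\eta$ for all $W$. Since $-W$ is also a $p$-weight, the lemma follows.
\end{proof}

\section{Stability under refinement}\label{sec5}

In this section we prove Proposition \ref{key} apart from its last sentence. The same argument gives a second statement, which we need in Section \ref{sec6}.

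\begin{proposition}\label{scalar}
Let $M$ be a product of boundedly many spaces $V_j$, and let $p$ be bounded. Let $0<\eta\leq1/2$, $J\geq1$ and $T\zeta\leq\eta^C$. Let a $p$-weight $W$ on $V_d\times M$ be attached to each node of a state. Then there are a refinement by at most $J\eta^{-C}$ steps, and numbers $b\in[-1,1]$ attached to its nodes, such that
\[
\E_\omega\sup_\mu\bigl|\langle W,1\rangle_{\omega,\mu}-b\bigr|\leq\eta
\]
on every further refinement by at most $J$ steps. Here $\mu$ runs over the $p$-admissible measures at $\omega$.
\end{proposition}

\begin{proof}[Proof of both statements]
For Proposition \ref{key} let $\Sigma^p=\Sigma_j^p$. For Proposition \ref{scalar} let $\Sigma^p$ be the set of constants in $[-1,1]$, and call $(\mu,\pm1)$ a test. In this second setting the conclusion of Lemma \ref{hb} is trivial, because $\Psi\Theta$ is itself constant. The constant found at the end may be truncated to $[-1,1]$. In both settings the negative of a test is a test.

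We prove the result for all functions
\[
W=\E_\pi\Psi_\pi W_\pi,
\]
where $\pi$ ranges over a finite probability space, $\Psi_\pi\in\Sigma^p$, and the $W_\pi$ are $p$-weights whose systems have complexity at most $c$. We use induction on $c$. If $c=0$, then $W$ agrees with an element of $\Sigma^p$ and there is nothing to prove. Let $c\geq1$, and write
\[
W_\pi(x,y)=\E_\theta\E_\vartheta\,G(\vartheta+R_*(y))\prod_{R\neq R_*}G_R(\vartheta+R(y)).
\]
The variable $\theta$ indexes the convex combination, and its law depends on $(\pi,x)$. The system, the law of $\vartheta$ and the functions depend on $(\pi,x,\theta)$. The map $R_*$ is chosen so that all reductions at $R_*$ have complexity at most $c-1$.

We regard $G$ as one function of $(\pi,x,\theta,\vartheta)$. For another function $g$ of these variables, let $W[g]$ be the result of replacing $G$ by $g$ in $W$. At a descendant $\omega$, let $(\cdot,\cdot)_\omega$ be the inner product of such functions when $x\sim\lambda_\omega$. To a test $(\mu,\Theta)$ at $\omega$ we associate
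\begin{equation}\label{atom}
D(\pi,x,\theta,\vartheta)=\E_{m\sim\mu}(\Psi_\pi\Theta)(x,m)\prod_{R\neq R_*}G_R\bigl(\vartheta+(R-R_*)(m)\bigr).
\end{equation}
Then $|D|\leq1$, and shifting $\vartheta$ shows that
\begin{equation}\label{pair}
\langle W[g],\Theta\rangle_{\omega,\mu}=(g,D)_\omega+O(\zeta\|g\|_\infty).
\end{equation}

\emph{Step 1: energy decrement.} Let $J'\geq J$ be a number to be fixed below, and start with $\sigma=0$. Suppose that there are a refinement of the current state by at most $J'$ steps, and a test at each of its nodes, with $\E_\omega(G-\sigma,D)_\omega>\eta$. Then we pass to this refinement and replace $\sigma$ by $\sigma+\eta D$. After that we follow, from each node, the extended chain that Lemma \ref{hb} gives for its test.

By \eqref{mart}, such a round lowers $\E_\omega(G-\sigma,G-\sigma)_\omega$ by at least $\eta^2/2$. So the process stops after at most $2\eta^{-2}$ rounds, that is, after $O(J'\eta^{-2})$ steps. On the state $\mathfrak S$ that we reach, $\sigma=\eta\sum_iD_i$. By \eqref{pair}, $W[\sigma]$ replaces $W$ with error $2\eta$ for $J'$ steps.

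\emph{Step 2: making $\sigma$ structured.} Consider one of the $D_i$, at the node where it was chosen. For each $\pi$, apply Lemma \ref{hb} to $\Psi_\pi$ with $\eta^2$ in place of $\eta$. This gives $\Lambda=\eta^{-O(1)}$ and a function $\Phi_\pi$ which lies in $\Sigma^{p'}$ on $\mathfrak S$. Let $\widetilde D_i$ be \eqref{atom} with $\Lambda\Phi_\pi$ in place of $\Psi_\pi\Theta$.

Replacing $G$ by the sign of $D_i-\widetilde D_i$ in $W_\pi$ gives a $p$-weight. The computation in \eqref{pair} and Lemma \ref{hb} therefore show that $D_i-\widetilde D_i$ has $L^1$ norm $O(\eta^2)$ at that node. By \eqref{mart} this remains true, on average, on all refinements. Put $\tilde\sigma=\eta\sum_i\widetilde D_i$. Then $\sigma-\tilde\sigma$ has average $L^1$ norm $O(\eta)$. By \eqref{pair}, $W[\tilde\sigma]$ replaces $W$ with error $O(\eta)$ for $J'$ steps.

\emph{Step 3: the complexity drops.} Let $\omega$ be a node of $\mathfrak S$ and $y\in\cB(\omega)$. Since we followed the chain of the measure $\mu$ defining $D_i$, this measure is $p\zeta$-invariant under $y$. In $W[\widetilde D_i](x,y)$ we shift $\vartheta$ by $-R_*(y)$ and replace $m$ by $m+y$. Up to an error $O(\Lambda\zeta)$, the result is
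\[
\Lambda\,\E_{\pi,m}\Psi_\pi(x,y)\Phi_\pi(x,y+m)\,\E_\theta\E_\vartheta\prod_{R\neq R_*}G_R\bigl(\vartheta+(R-R_*)(y)\bigr)G_R\bigl(\vartheta+(R-R_*)(y+m)\bigr).
\]
The function $\Psi_\pi(x,y)\Phi_\pi(x,y+m)$ is in $\Sigma^{p+p'}$, and the law of $(\pi,m)$ does not depend on $x$. The inner average is a $2p$-weight, because $y$ and $y+m$ lie in the box on which $W_\pi$ was given. Its systems are reductions of the original ones.

Hence, up to a negligible error, $W[\tilde\sigma]$ is $\Lambda'=2\Lambda/\eta$ times a function of the same form as $W$ with complexity at most $c-1$. Apply the induction hypothesis to this function, with error $\eta/\Lambda'$ for $J$ steps. This takes at most $J\eta^{-O(1)}$ steps, a bound that does not depend on $J'$. We let $J'$ be this bound plus $J$. The total error is $O(\eta)$, and rescaling $\eta$ completes the induction.

If $j=1$ in Proposition \ref{key}, we take $c=1$ and $\Psi_\pi=1$, with trivial variables $\pi,\theta,\vartheta$. The weights in Step 2 are then independent of $y$, as Lemma \ref{hb} requires, and so is the final function $\Phi$.
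\end{proof}

\section{The top level}\label{sec6}

It remains to show that for $j=d$ the function $\Phi$ can be replaced by a constant. We first observe that a correlation of large mean square has a large average for some admissible measure.

\begin{lemma}\label{bias}
Let $\omega$ have depth $t$, let $w$ be a $p$-correlation on $\cB(\omega)\subset M$, and let $\mu_0$ be the product of the measures $\lambda_j^{t+1}(q_\omega)$ on the factors of $M$. Then there is a $2$-admissible measure $\mu$ at $\omega$ with
\[
\E_{\mu_0}w^2\leq|\E_\mu w|+O(\zeta^{1/C}).
\]
\end{lemma}

\begin{proof}
Regard $w$ as a function of the $r\leq n_0^{O(1)}$ coefficients of the generators \eqref{gens}. Then $\mu_0$ becomes the uniform measure on $[L]^r$, where $L=L_{t+1}$. Give the coefficient of $a^\beta q_\omega^l\tau^i$ the exponent $l$. Let $s\geq2$ bound the complexity of $w$.

We apply Lemma \ref{tiles} with $\ell=L_{t+2}^3$ and $X=n_0^{C'}$, where $C'$ is large but independent of $C_3$. If $C_3$ is large, the steps $m$ in that lemma are at most $L_{t+2}^{E_0}\leq L$. The uniform measure on a tile of step $m$ is then $2$-admissible, with chain $q_\omega,q_\omega,mq_\omega$. We obtain such a measure $\mu$ and a function $g$ with
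\[
|g|\leq|\E_\mu w|,\qquad \|w-g\|_{U^s[L]^r}\leq e^{-X}.
\]

Let $f=(w-g)/2$, extended by zero to $\Z^r$. Let $\nu$ be uniform on $[L']^r$, where $L'=\lfloor\zeta L/r\rfloor$. By Lemma \ref{anti}, $\E_{\mu_0}wf\preceq[f]_{\nu^{(s)}}$. Let $\phi$ be the law of the difference of two independent samples from $\nu$. Extending the sum over the base point to $\Z^r$ adds nonnegative terms, so
\[
[f]_{\nu^{(s)}}\leq L^{-r}\sum_{z,h_1,\ldots,h_s}\phi(h_1)\cdots\phi(h_s)\prod_{\chi\in\{0,1\}^s}f(z+\chi\cdot h).
\]
The Fourier transform of $\phi$ has $L^1$ norm $(L')^{-r}$. Expand each $\phi(h_l)$ by Fourier inversion. Then use the Gowers--Cauchy--Schwarz inequality and the invariance of the $U^s$ norm under modulation. This gives
\[
[f]_{\nu^{(s)}}\leq(L/L')^{rs}\|f\|_{U^s[L]^r}^{2^s}\leq\zeta.
\]
Thus $\E_{\mu_0}w^2=\E_{\mu_0}wg+O(\zeta^{1/C})$, and the lemma follows.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{key}]
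Let $j=d$. By Section \ref{sec5} it is enough to replace a function $\Phi\in\Sigma_d^p$ by a constant, with error $\eta$ for $J$ steps. If $d=1$, then $\Phi$ is independent of $y$. Let $s$ be given by Lemma \ref{control}, and let $\eta_1$ be a large bounded power of $\eta$.

Apply Proposition \ref{scalar} to $\Phi$ with error $\eta_1$, obtaining numbers $b$. Put $U=(\Phi-b)/2\in\Sigma_d^p$. For $0\leq i\leq s$ and $h=(h_l^0,h_l^1)_{l\leq i}\in V_d^{2i}$, define
\[
U_i(x;y,h)=\prod_{\chi\in\{0,1\}^i}U\bigl(x+h_1^{\chi_1}+\cdots+h_i^{\chi_i},y\bigr).
\]
After one more step, each $U_i$ is a weight with $M=V_1\times V_d^{2i}$. This is where we use that $\Phi$ is structured along all of $V_d$.

Apply Proposition \ref{scalar} to $U_1,\ldots,U_s$ in turn, with error $\eta_1$, obtaining numbers $b_1,\ldots,b_s$. Set $b_0=0$. In each of these $s+1$ applications we allow enough steps to cover the later ones, and we take the admissibility parameter large enough for the measures used below. We reach a state $\mathfrak S$ such that
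\begin{equation}\label{stable}
\E_\omega\sup_\mu\bigl|\langle U_i,1\rangle_{\omega,\mu}-b_i\bigr|\leq\eta_1\qquad(0\leq i\leq s)
\end{equation}
on \emph{every} refinement of $\mathfrak S$ by at most $J$ steps.

We claim that
\begin{equation}\label{lower}
\E|b_{i+1}|\leq\E|b_i|+3\eta_1\qquad(0\leq i<s).
\end{equation}
Let $\omega$ be a node of $\mathfrak S$, of depth $t$. Let $\omega'$ be its random child with $q_{\omega'}=q_\omega$, and put
\[
w_{\omega'}(y,h)=\E_{x\sim\lambda_{\omega'}}U_i(x;y,h).
\]
This is an average of correlations, hence a correlation. Let $\mu_0$ be the product of the measures $\lambda^{t+2}_j(q_\omega)$ on the factors of $V_1\times V_d^{2i}$. Let $\mu_1$ be the product of $\mu_0$ with two copies of $\lambda_d^{t+1}(q_\omega)$, for the variables $h_{i+1}^0$ and $h_{i+1}^1$. Then $\mu_1$ is admissible at $\omega$, and
\[
\langle U_{i+1},1\rangle_{\omega,\mu_1}=\E_{\omega'}\E_{\mu_0}w_{\omega'}^2.
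\]
By Lemma \ref{bias}, each $\omega'$ has an admissible measure $\mu$ with
\[
\E_{\mu_0}w_{\omega'}^2\leq|\langle U_i,1\rangle_{\omega',\mu}|+\eta_1.
\]
Using \eqref{stable} for $i+1$ at $\omega$, and for $i$ at $\omega'$, we get \eqref{lower}. Since $b_0=0$, it follows that $\E|b_s|=O(\eta_1)$.

Finally, let $(\mu,\Theta)$ be a test of level $d$ at a node $\omega$ of a refinement of $\mathfrak S$ by at most $J$ steps. Apply Lemma \ref{control} with $\nu$ the law of $(v,0)$, where $v\sim\lambda'=\lambda_d^{t'}(q')$ and $t'$ is the depth belonging to $q'$. This gives
\[
\langle U,\Theta\rangle_{\omega,\mu}\preceq[U]_{\nu^{(s)}}=\langle U_s,1\rangle_{\omega,\mu\times(\lambda')^{2s}}.
\]
The measure on the right is admissible with a bounded parameter. By \eqref{stable},
\[
\E_\omega\sup_{(\mu,\Theta)}|\langle U,\Theta\rangle_{\omega,\mu}|=O(\eta_1^{1/C}).
\]
So $b$ replaces $\Phi$ with error $\eta$ for $J$ steps. This proves Proposition \ref{key}, and with it Theorems \ref{thm1} and \ref{thm2}.
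\end{proof}

\appendix

\section{Tiles and nilsequences}\label{appA}

In this appendix constants depend only on $s$. For $f:[L]^r\to\mathbb C$, extended by zero, let $\|f\|_{U^s[L]^r}$ be the Gowers norm of $f$ on $\Z^r$ with counting measure, divided by $L^{r(s+1)/2^s}$. We use the following theorem of Leng, Sah and Sawhney \cite[Theorem 1.2]{LSS1}. For $r=1$ our normalization agrees with theirs up to a constant.

\begin{theorem}\label{inverse}
Let $s\geq2$ and $0<\eta<1/2$. Let $f:[N]\to\mathbb C$ satisfy $|f|\leq1$ and $\|f\|_{U^s[N]}\geq\eta$, and put $Y=\log^C(2/\eta)$. Then there are a nilmanifold $G/\Gamma$ of degree $s-1$, dimension at most $Y$ and complexity at most $e^Y$, a polynomial sequence $g$ in $G$, and a function $\phi$ on $G/\Gamma$ of supremum norm and Lipschitz constant at most $1$, such that
\[
|\E_{n\in[N]}f(n)\overline{\phi(g(n)\Gamma)}|\geq e^{-Y}.
\]
\end{theorem}

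We also need standard facts on Mal'cev coordinates. The coordinates are divided into levels $1,\ldots,s-1$, and $\Gamma$ is the set of points with integer coordinates. Those of level $i$ define a homomorphism on the $i$th group $G_i$ of the filtration, with kernel $G_{i+1}$. Polynomial sequences $\Z^r\to G$ form a group, and a sequence is polynomial exactly when its coordinates of level $i$ are polynomials of degree at most $i$ for all $i$ \cite[Section 6]{GT}. Between points with coordinates in $[-2,2]$, the distance is at most $\exp(Y^{O(1)})$ times the largest difference of coordinates \cite[Lemma B.3]{Leng}.

Fix positive integer exponents $l_1,\ldots,l_r$. A \emph{tile} of side $\ell$ and step $m$ is a set
\[
x+\{(m^{l_1}z_1,\ldots,m^{l_r}z_r):z\in[\ell]^r\}\subset\Z^r.
\]
We parametrize it by $z$. A tile of a tile is a tile, and the steps multiply.

\begin{lemma}\label{tiles}
Let $s,\ell,X\geq2$ and $r,l_1,\ldots,l_r\leq X$, and let $L\geq L_*=\ell^{\exp\exp(X^C)}$. Let $f:[L]^r\to[-1,1]$. Let $\beta$ be the largest absolute value of the average of $f$ over a tile in $[L]^r$ of side $\ell$ and step at most $L_*$. Then there is a function $g$ with $|g|\leq\beta$ and $\|f-g\|_{U^s[L]^r}\leq e^{-X}$.
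\end{lemma}

\begin{proof}
We say that a property can be \emph{achieved by tiling} if, for any given $\rho\geq\exp(-X^{O(1)})$, all but a fraction $\rho$ of $[L]^r$ can be partitioned into tiles of side $\ell$ and step at most $L_*$ that have the property, once the constant in $L_*$ is large enough. Boundedly many tilings can be carried out in succession, at the cost of enlarging this constant.

\emph{Polynomials.} Take $\exp(X^{O(1)})$ real polynomials on $\Z^r$ of degree at most $s$. We claim that the following can be achieved by tiling. On each tile, each polynomial is the sum of a polynomial with integer coefficients and a polynomial with values in a subinterval of $[-1,2]$ of length $\rho$, neither of larger degree than the original.

On a tile of step $m$, a coefficient $\alpha$ of the top degree becomes $m^{j}\alpha$, where $1\leq j\leq sX$. This does not depend on the position of the tile. By Lemma \ref{frac}, some $m\leq\ell^{\exp\exp(X^{O(1)})}$ puts all these numbers within $\rho/(4s(r\ell)^s)$ of integers. Cut the $i$th copy of $[L]$ into intervals of length $m^{l_i}\ell$, and each interval into progressions of step $m^{l_i}$. This covers all but a fraction $rm^X\ell/L$ of the box by tiles. On each tile the part of top degree is an integer form plus a form of size at most $\rho/4s$. Repeat on each tile with the remaining parts of lower degree. At the end only constants remain, and we split them into integer and fractional parts.

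\emph{Nilsequences.} Take $\exp(X^{O(1)})$ nilsequences $\phi(g(z)\Gamma)$ on $\Z^r$, with parameters as in Theorem \ref{inverse} and $Y=X^{O(1)}$. We claim that we can achieve by tiling that each of them varies by at most $\rho$ on each tile.

Put $g_1=g$, and suppose that $g_i$ is a polynomial sequence with values in $G_i$. Apply the first claim to the coordinates of level $i$ of all the $g_i$. On each tile let $\gamma_i$ and $\epsilon_i$ be the sequences whose coordinates of level $i$ are the integer parts and the almost constant parts respectively, and whose other coordinates vanish. Then $\gamma_i$ takes values in $\Gamma$, and $g_{i+1}=\epsilon_i^{-1}g_i\gamma_i^{-1}$ is a polynomial sequence with values in $G_{i+1}$. After $s-1$ rounds, $g\Gamma=\epsilon_1\cdots\epsilon_{s-1}\Gamma$ on each tile. The coordinates of $\epsilon_1\cdots\epsilon_{s-1}$ are exactly the almost constant parts. The bound on distances proves the claim.

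\emph{Conclusion.} Suppose that the lemma fails, and let $|g|\leq\beta$. The map $z\mapsto1+\sum_i(z_i-1)(2L)^{i-1}$ is a Freiman isomorphism from $[L]^r$ onto a subset of $[(2L)^r]$. It carries $f-g$ to a function of $U^s$ norm at least $2^{-r}e^{-X}$. By Theorem \ref{inverse}, there is a real nilsequence $\psi$ on $\Z^r$ of the kind just considered with
\[
\E(f-g)\psi\geq\xi=\exp(-X^{O(1)}).
\]
By the minimax theorem, one convex combination $\Psi$ of such nilsequences satisfies $\E(f-g)\Psi\geq\xi/2$ for all $g$ with $|g|\leq\beta$. By random sampling, there is an average $\Psi'$ of $\lceil256\xi^{-2}\rceil$ of them with $\|\Psi-\Psi'\|_2\leq\xi/16$. So $\E(f-g)\Psi'\geq3\xi/8$ for all such $g$.

Now tile so that $\Psi'$ varies by at most $\xi/16$ on each tile, with at most a fraction $\xi/16$ of the box left uncovered. Let $g$ be the average of $f$ on each tile, and zero elsewhere. Then $|g|\leq\beta$ and $\E(f-g)\Psi'\leq3\xi/16$, a contradiction.
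\end{proof}

\section{Small fractional parts}

The following is classical. We include a proof because we need explicit dependence on the degree. Constants in this appendix are absolute.

\begin{lemma}\label{frac}
Let $\alpha_1,\ldots,\alpha_D\in\R$, let $j_1,\ldots,j_D\in[J]$, and let $0<\rho\leq1/2$. Then there is an integer $1\leq m\leq\rho^{-C^{JD}}$ with $\|m^{j_i}\alpha_i\|\leq\rho$ for all $i$.
\end{lemma}

\begin{proof}
We first prove a form of Weyl's inequality. Let $0<\theta\leq1/2$, put $K_j(\theta)=\theta^{-C_0^j}$ with $C_0$ large, and let $M\geq K_j(\theta)$. Let $P$ have degree at most $j$, with coefficient $\alpha$ in degree $j$. Suppose that $|\sum_{m\in I}e(P(m))|\geq\theta M$ for an interval $I\subset[M]$. We claim that
\[
\|r\alpha\|\leq K_j(\theta)M^{-j}\quad\text{for some }1\leq r\leq K_j(\theta).
\]
For $j=1$ this follows by summing a geometric series. For $j\geq2$, squaring shows that the sum for $P(m+h)-P(m)$ has size at least $\theta^5M$ for at least $\theta^5M$ values $h\in[M]$. Put $K'=K_{j-1}(\theta^5)$. By induction and the pigeonhole principle, one $r\leq K'$ satisfies $\|rj\alpha h\|\leq K'M^{1-j}$ for at least $\theta^5M/K'$ values of $h$.

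We now use \cite[Lemma 3.2]{GT}. It states that if $\|h\gamma\|\leq\epsilon\leq\eta/4$ for at least $\eta M$ values $h\in[M]$, where $0<\eta<1/2$ and $M\geq\eta^{-C}$, then $\|r'\gamma\|\leq\epsilon\eta^{-C}/M$ for some $1\leq r'\leq\eta^{-C}$. Since $j\leq K'$, all losses are at most $(K')^{O(1)}\leq K_j(\theta)$, and the claim follows.

Next let $D=1$. Put $K=K_j(\rho^C)$ and $M=\lceil K^3\rceil$, and suppose that $\|m^j\alpha\|>\rho$ for all $m\in[M]$. The Erd\H os--Tur\'an inequality gives an integer $1\leq\xi\leq K$ with $|\sum_{m\leq M}e(\xi\alpha m^j)|\geq\rho^CM$. By the claim, $\|r\xi\alpha\|\leq KM^{-j}$ for some $r\leq K$. Then $m=r\xi\leq K^2$ satisfies $\|m^j\alpha\|\leq K^{2j-1}M^{-j}\leq\rho$, a contradiction.

For general $D$, let $M$ be the bound for $D-1$ numbers. Choose $m_1$ with $\|m_1^{j_D}\alpha_D\|\leq\rho M^{-J}$. Then choose $m_2\leq M$ for the numbers $m_1^{j_i}\alpha_i$ with $i<D$. The product $m=m_1m_2$ has the required properties.
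\end{proof}

\end{document}
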